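\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Dihedral quartic fields and nonvanishing]{Dihedral quartic fields and nonvanishing of Artin $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a quartic field whose normal closure has Galois group $D_4$, and let $\rho_F$ be the associated irreducible two-dimensional Galois representation. We prove unconditionally that $L(1/2,\rho_F)\neq0$ for at least $4/27$ of these fields, when they are ordered by the conductor of $\rho_F$. We also show that over any number field of given degree at least $19/27-\eps$ of the quadratic Hecke $L$-functions are nonzero at the central point, as soon as the bound on the conductor exceeds a fixed power of the discriminant.
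\end{abstract}

\maketitle

\section{Introduction}

One expects the $L$-function of an irreducible Artin representation of $\mathbb Q$ to be nonzero at the central point unless its root number forces a zero. In most natural families it is already a difficult problem to prove this for a positive proportion of the members.

The model result concerns quadratic fields. Soundararajan \cite{S} proved that $L(1/2,\chi_{8d})\ne0$ for at least $7/8$ of the odd squarefree $d>0$, and Gao \cite{G} obtained the same proportion for a family of quadratic characters of $\mathbb Q(i)$. For non-Galois cubic fields of discriminant up to $X$, Shankar, S\"odergren and Templier \cite{SST} found at least $X^{0.67}$ nonzero central values, and Ahlquist \cite{A2} obtained the proportion $3/4$ on the Generalized Riemann Hypothesis.

Our subject is the family of $D_4$-quartic fields. Such a field $F$ has a unique quadratic subfield $K$, and
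\[
\zeta_F(s)=\zeta_K(s)L(s,\rho_F),
\]
where $\rho_F$ is irreducible of dimension two. Let $\mathcal F(X)$ be the set of isomorphism classes of $F$ for which $\rho_F$ has conductor at most $X$. Altu\u g, Shankar, Varma and Wilson \cite{ASVW} showed that $|\mathcal F(X)|$ is asymptotic to a constant times $X\log X$. Durlanik \cite{Du} (see also \cite[Section 1]{A1}) proved that
\begin{equation}\label{eq:Du}
\frac1{|\mathcal F(X)|}\sum_{\substack{F\in\mathcal F(X)\\ L(1/2,\rho_F)\neq0}}1\gg X^{-1/4},
\end{equation}
and obtained $X^{-\eps}$ on the Generalized Lindel\"of Hypothesis. Gao's theorem, applied to the fields containing $\mathbb Q(i)$, improves the right side of \eqref{eq:Du} to $1/\log X$. Over $\mathbb F_q(T)$ with $q$ large and odd, where the Riemann Hypothesis is available, Ahlquist \cite{A1} reached $77\%$. We obtain a positive proportion over $\mathbb Q$ without any hypothesis.

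\begin{theorem}\label{thm1}
As $X\to\infty$ we have
\[
\frac1{|\mathcal F(X)|}\sum_{\substack{F\in\mathcal F(X)\\ L(1/2,\rho_F)\neq0}}1\geq\frac4{27}-o(1).
\]
Moreover, $\zeta_F(1/2)\ne0$ for a positive proportion of $F\in\mathcal F(X)$.
\end{theorem}

The function $L(s,\rho_F)$ is the $L$-function of a quadratic Hecke character of $K$. The fields $F$ for which $K$ has discriminant $X^{o(1)}$ have density zero in $\mathcal F(X)$. A theorem over each fixed $K$ is therefore not enough, and one needs a result that is uniform in a polynomial range. We prove such a result in every degree. Write $q(\chi)$ for the norm of the conductor of a Hecke character $\chi$.

\begin{theorem}\label{thm2}
For every $n\geq1$ and $\eps>0$ there is a constant $A$ with the following property. If $K$ is a number field of degree $n$ and absolute discriminant $D$, and $B\geq(2D)^A$, then
\[
\sum_{\substack{q(\chi)\leq B\\ L(1/2,\chi)\neq0}}1\geq\Big(\frac{19}{27}-\eps\Big)\sum_{q(\chi)\leq B}1,
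\]
where $\chi$ runs over the quadratic Hecke characters of $K$.
\end{theorem}

The constant is smaller than the $7/8$ of \cite{S,G}. For a general $K$, however, we know of no earlier unconditional positive proportion, even with $K$ fixed. For characters of order $r\geq3$ over a fixed field containing the $2r$th roots of unity, a positive proportion was recently obtained by Diaconu, Ion, Pa\c sol and Popa \cite{DIPP}. Like them, we derive twisted moments from a multiple Dirichlet series and then mollify. To pass to $\mathcal F(X)$ we use the outer automorphism of $D_4$ as in \cite{ASVW}, and we integrate over the size of the subfield as in \cite{A1}.

In Theorem \ref{thm2} the function $\zeta_K$ may have an exceptional zero. Such a zero is known to make mollifiers more efficient, by work of Conrey and Iwaniec \cite{CI}, Bui, Pratt and Zaharescu \cite{BPZ}, and \v Cech and Matom\"aki \cite{CM}. We verify that in our family it does no harm, whatever its distance from $1$. The zero-free half-plane announced in \cite{O}, together with Stark's work \cite{St}, would exclude this case, but we do not use it.

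\section{Setup}

Let $K$ be a number field of degree $n$ with $r_2$ complex places and absolute discriminant $D$. Let $\kappa$ be the residue of $\zeta_K$ at $1$, and let $h$ be the order of the $2$-torsion of the class group. We have the classical bounds
\begin{equation}\label{eq:hk}
h\ll D,\qquad D^{-1/2}\ll\kappa\ll D^\eps,\qquad\text{and}\qquad h,\ \kappa^{-1}\ll D^\eps\quad\text{if }n=2,
\end{equation}
the last two by genus theory and Siegel's theorem. Let $\cX$ be the group of Hecke characters with $\chi^2=1$, and let $\cX_v$ be its local analogue at a place $v$.

Fix $Y\geq2$. Let $S$ consist of the archimedean places and the places above the rational primes up to $Y$. A superscript $S$ means that the Euler factors in $S$ are omitted, and we write $\zeta^S$ for $\zeta_K^S$. The ideals $\fj,\fl,\fm$ are always integral and coprime to $S$. For a prime ideal $\fp$ we put $p=N\fp$.

A \emph{type} is an element $\xi$ of $\prod_{v\in S}\cX_v$. Let $q(\xi)=\prod_{v\in S}q(\xi_v)$, and let $\cX_\xi$ be the set of $\chi\in\cX$ with $\chi_v=\xi_v$ for all $v\in S$. To avoid a squarefree sieve we enlarge $\cX_\xi$ to the set $\cD_\xi$ of pairs $d=(\chi,\fj)$ with $\chi\in\cX_\xi$. The pairs with $\fj\neq1$ will make up a proportion $O(1/Y)$. We put
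\[
|d|=q(\chi)N\fj^2,\qquad \chi_d(\fl)=\mathbf 1_{(\fl,\fj)=1}\chi(\fl),\qquad L(s,d)=L^S(s,\chi)C_\fj(s,\chi).
\]
Here, as in Zagier's $L$-series \cite{Z}, the factor $C_\fj$ is multiplicative in $\fj$ and
\begin{equation}\label{eq:C}
\sum_{j\geq0}C_{\fp^j}(s,\chi)t^j=\frac{1-\chi(\fp)p^{-s}t}{(1-t)(1-p^{1-2s}t)}.
\end{equation}
From \eqref{eq:C} we see that $C_\fj(s,\chi)=N\fj^{1-2s}C_\fj(1-s,\chi)$, and that $C_\fj(s,\chi)\ll N\fj^\eps$ for $\re s\geq1/2$. Quadratic Hecke characters have root number $1$, so
\begin{equation}\label{eq:fe}
L(s,d)=(D|d|)^{1/2-s}\gamma(s)L(1-s,d),\qquad \gamma(s)=\prod_{v\in S}\frac{L_v(1-s,\xi_v)}{L_v(s,\xi_v)}.
\end{equation}
The function $\gamma$ is holomorphic for $\re s<1$, has polynomial growth in vertical strips there, and satisfies $\gamma(1/2)=1$.

We shall average over $|d|\leq B$, and we write $X=DB$ and $\cL=\log X$. Our mollifier is
\begin{equation}\label{eq:moll}
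M(d)=\sum_\fm\frac{\mu(\fm)\chi_d(\fm)}{\sqrt{N\fm}}P\Big(\frac{\log N\fm}{\cL}\Big),
\end{equation}
where $P$ is a fixed real smooth function with compact support in $(-\infty,\theta]$.

\begin{remark}
The letter $W$ denotes a fixed smooth function on $[0,\infty)$ with compact support. Its Mellin transform $\widetilde W(w)$ is holomorphic and rapidly decaying in $\re w>0$. Implied constants never depend on $K$. They may depend on $n$, on $Y$, on the small positive parameters $\eps,\delta$, and on fixed functions, except that in $O(Y^{-1/2})$ and $O(1/Y)$ they do not depend on $Y$.
\end{remark}

\section{Various lemmas}

The Hilbert symbol identifies $\cX_v$ with $K_v^\times/K_v^{\times2}$ and gives a symmetric perfect pairing $\langle\,,\rangle$ on $\cX_v$. For $f:\cX_v\to\mathbb C$ put
\[
\widehat f(\psi)=\frac12\sum_{\chi\in\cX_v}f(\chi)\langle\chi,\psi\rangle.
\]
The corresponding Poisson summation formula is Theorem \ref{thm:poisson} in the Appendix.

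At $\fp\notin S$ there are two unramified and two ramified characters, and all our functions will depend only on $\nu=\chi(\fp)\in\{1,-1,0\}$. An unramified $\chi$ pairs to $1$ with an unramified character, and to $\chi(\fp)$ with a ramified one. Hence, with $f^\pm=(f(1)\pm f(-1))/2$,
\begin{equation}\label{eq:hat}
\widehat f(\nu)=f^++\nu f(0)\quad(\nu=\pm1),\qquad \widehat f(0)=f^-.
\end{equation}
At these places $f\mapsto\widehat f$ is an involution. Given $\fl$, we write $T=S\cup\{\fp:\fp\mid\fl\}$. We also set
\[
c_\xi=2^{-|S|}q(\xi)^{-1}\operatorname*{Res}_{s=1}\zeta^S(s)\asymp\kappa,\qquad c_K=\frac{2^{-r_2}\kappa}{\zeta_K(2)}.
\]

\begin{lemma}[Orthogonality]\label{lem:orth}
For $B\geq1$ we have
\begin{align}
\sum_{d\in\cD_\xi}\chi_d(\fl)W\Big(\frac{|d|}B\Big)&\ll\mathbf 1_{\fl=\square}\,\kappa B+hB^\eps(DN\fl)^{1/2+\eps},\label{eq:o1}\\
\sum_{d\in\cD_\xi}W\Big(\frac{|d|}B\Big)&=c_\xi\widetilde W(1)B+O(hD^{1/4}B^{1/2+\eps}),\label{eq:o2}\\
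\sum_{\chi\in\cX_\xi}W\Big(\frac{q(\chi)}B\Big)&=\frac{c_\xi\widetilde W(1)B}{\zeta^S(2)}+O(hD^{1/4}B^{1/2+\eps}).\label{eq:o3}
\end{align}
Furthermore $\sum_\xi c_\xi=c_K\zeta^S(2)$.
\end{lemma}

\begin{proof}
For $\re w>1$ the series $\sum_d\chi_d(\fl)|d|^{-w}$ has the form $\sum_{\chi\in\cX}\prod_vf_v(\chi_v)$. For $v\in S$ the function $f_v$ is $q(\xi_v)^{-w}$ times the indicator of $\xi_v$. For $\fp^e\|\fl$ with $e\geq1$ we have $f_\fp(\nu)=\nu^e$. For $\fp\notin T$ we have $f_\fp(\pm1)=1/(1-y^2)$ and $f_\fp(0)=y/(1-y^2)$, where $y=p^{-w}$. By Theorem \ref{thm:poisson} and \eqref{eq:hat},
\[
\sum_{d\in\cD_\xi}\frac{\chi_d(\fl)}{|d|^w}=2^{-|S|}q(\xi)^{-w}\sum_\psi L^T(w,\psi)\prod_{v\in S}\langle\xi_v,\psi_v\rangle.
\]
Here $\psi\in\cX$ is ramified, outside $S$, exactly at the primes dividing $\fl$ to an odd power. By Kummer theory $O(h)$ elements of $\cX$ are unramified outside $S$, so there are $O(h)$ terms. The trivial character occurs only if $\fl$ is a square.

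Now apply Mellin inversion and the convexity bound. Moving the contour to $\re w=\eps$ gives \eqref{eq:o1}, and moving it to $\re w=1/2+\eps$ gives \eqref{eq:o2}. For \eqref{eq:o3} we first divide the series by $\zeta^S(2w)$.

Serre's mass formula \cite{Se} gives $\frac12\sum_{\chi\in\cX_\fp}q(\chi)^{-1}=1+1/p$ for every $\fp$. The same sum is $1$ at a real place and $1/2$ at a complex place. This proves the last assertion.
\end{proof}

Summing \eqref{eq:o3} over $\xi$ and approximating the indicator of $[0,1]$, we get a uniform version of the count in \cite{CDO}:
\begin{equation}\label{eq:count}
\#\{\chi\in\cX:q(\chi)\leq B\}\sim c_KB\qquad\text{whenever}\quad hD^{1/4}B^{1/2+\eps}=o(\kappa B).
\end{equation}

\begin{lemma}\label{lem:ms}
For $\re s\geq1/2$ we have
\[
\sum_{1\neq\chi\in\cX}\frac{|L(s,\chi)|^2}{q(\chi)^{1+\eps}}\ll hD^{3/2+\eps}(2+|s|)^{n+1}.
\]
\end{lemma}

\begin{proof}
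By a dyadic decomposition it is enough to show that the sum of $|L(s,\chi)|^2$ over the nontrivial $\chi\in\cX_\xi$ with $q(\chi)\leq B$ is $O(hD^{3/2+\eps}B^{1+\eps}(2+|s|)^{n+1})$. This is clear for $\re s\geq2$. By the Phragm\'en--Lindel\"of principle for the vector $(L(s,\chi))_\chi$, we may assume that $\re s=1/2$.

We use the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK}, truncate it at $N=(DB(2+|s|)^n)^{1/2+\eps}$, and separate the variables by writing the weight as a Mellin integral. The part of the summation variable composed of primes in $S$ is removed by the triangle inequality, at a bounded cost. We are left with sums of $a_\fa\chi(\fa)N\fa^{-1/2}$ over $\fa$ coprime to $S$, where $|a_\fa|\leq1$ and $a_\fa$ is independent of $\chi$. Take $W\geq\mathbf 1_{[0,1]}$. By positivity and \eqref{eq:o1}, the sum over $\chi$ of the squares of their absolute values is at most
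\[
\sum_{d\in\cD_\xi}W\Big(\frac{|d|}B\Big)\bigg|\sum_{N\fa\leq N}\frac{a_\fa\chi_d(\fa)}{\sqrt{N\fa}}\bigg|^2\ll N^\eps\big(B+hD^{1/2}N^2\big).
\]
This is the required bound.
\end{proof}

We next describe $\zeta_K$ near $1$. Put $g_\eta(z)=(z+\eta)/z$ for $0\leq\eta<\infty$, and $g_\infty(z)=1/z$. Consider a sequence of pairs $(K,X)$ with $n$ fixed and $X\to\infty$. We say that it \emph{has parameter} $\eta$ if
\begin{equation}\label{eq:param}
\frac{\zeta_K(1+z/\cL)}{\zeta_K(1+1/\cL)}\longrightarrow\frac{g_\eta(z)}{g_\eta(1)}
\end{equation}
locally uniformly in $\mathbb C\setminus\{0\}$. The same then holds for $\zeta^S$. We call a quadratic field $K$ \emph{regular} if $\zeta_K(s)/\zeta(s)=L(s,\chi_K)$ has no zero in $|s-1|\leq1/10$.

\begin{lemma}\label{lem:zeta}
\begin{enumerate}
\item[(i)] For $\re z\geq1/2$ and $\cL\geq1$, the ratio $\zeta^S(1+z/\cL)/\zeta^S(1+1/\cL)$ and its reciprocal are $\ll(2+|z|)^{O(n)}$.
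\item[(ii)] A sequence with $\log 2D=o(\cL)$ has a subsequence with some parameter $\eta\in[0,\infty]$.
\item[(iii)] A sequence of regular quadratic fields with $D\leq X$ has parameter $\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The logarithm of the ratio in (i) is
\[
\ll n+n\sum_{\ell\text{ prime}}\frac1\ell\min\Big(\frac{|z|\log\ell}{\cL},\ \ell^{-1/(2\cL)}\Big)\ll n\log(2+|z|).
\]

For (ii), recall from \cite[Lemma 3]{St} that for some $c>0$ the disc $|s-1|\leq2c/\log2D$ contains at most one zero $\beta$ of $\zeta_K$, which is real and simple. On the disc of half this radius the logarithmic derivative of $(s-1)\zeta_K(s)/(s-\beta)$ is $O(\log2D)$, where the factor $s-\beta$ is omitted if there is no such zero. To see this, compare the partial fraction expansions at $s$ and at $s_0=1+1/\log2D$. Each other nontrivial zero $\varrho$ contributes $O(\re(s_0-\varrho)^{-1})$ to the difference, and these terms sum to $O(\log 2D)$. Hence the function is constant up to a factor $1+o(1)$ for $s=1+O(1/\cL)$. Now pass to a subsequence on which $(1-\beta)\cL\to\eta$, taking $\eta=\infty$ if $\beta$ does not exist.

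In (iii) the partial fraction expansion gives $(L'/L)(s,\chi_K)\ll\log D$ for $|s-1|\leq1/20$. Apply the three circles theorem with centre $1+1/100$ and radii $1/200$, $1/50$, $1/25$. It gives $(L'/L)(s,\chi_K)\ll(\log D)^{2/3}=o(\cL)$ for $|s-1|\leq1/100$, and \eqref{eq:param} follows.
\end{proof}

\section{Main proposition and deduction of Theorem \ref{thm1} and Theorem \ref{thm2}}

Let $\mathcal P(K,X)$ be the proportion of $\chi\in\cX$ with $Dq(\chi)\leq X$ for which $L(1/2,\chi)\neq0$. Both theorems rest on the following result, whose proof occupies Sections \ref{sec:prep}--\ref{sec:tw}.

\begin{proposition}\label{main}
Consider a sequence of pairs $(K,X)$ with parameter $\eta$.
\begin{enumerate}
\item[(i)] Suppose that $\eta=\infty$, and that for some fixed $\theta,\delta_0>0$ we have
\begin{equation}\label{eq:range}
h\kappa^{-1}D^3X^{2\theta}\ll X^{1/2-\delta_0}.
\end{equation}
Then $\liminf\mathcal P(K,X)\geq1-(1+2\theta)^{-3}$.
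\item[(ii)] Suppose that $\log 2D=o(\log X)$. Then $\liminf\mathcal P(K,X)\geq19/27$, whatever the value of $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
Every two-dimensional Galois representation $\rho$ with image $D_4$ equals $\rho_F$ for exactly two isomorphism classes of $F$, so we may count representations. Let $K$ and $K'$ be the fixed fields of the two noncyclic subgroups of order four, with absolute discriminants $D$ and $D'$. Then $\rho$ is induced from exactly four quadratic characters, namely two conjugate characters of $K$ and two of $K'$. Conversely, if a quadratic character $\chi$ of a quadratic field is not Galois invariant, then it induces a representation with image $D_4$ and conductor $Dq(\chi)$.

At an odd ramified prime, inertia is generated by a reflection, by an element of order four, or by the central involution. The exponents of the prime in the conductor of $\rho$ are $1,2,2$ respectively, and its exponents in $DD'$ are $1,2,0$. Hence
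\begin{equation}\label{eq:cond}
\operatorname{cond}\rho=2^ab^2DD'\qquad\text{with integers }a\geq-6,\ b\geq1.
\end{equation}

By a \emph{pair} we now mean $(K,\chi)$ with $K$ quadratic, $\chi\in\cX$ and $Dq(\chi)\leq X$. Since $c_K=2^{-r_2}L(1,\chi_K)/(\zeta(2)L(2,\chi_K))$, it follows from \cite[Theorem 2]{ASVW} that
\begin{equation}\label{eq:ck}
\sum_{D\leq U}\frac{c_K}D\sim c_0\log U
\end{equation}
for some $c_0>0$, the sum being over quadratic fields. By \eqref{eq:hk}, the formula \eqref{eq:count} holds with $B=X/D$ uniformly for $D\leq8\sqrt X$. By \eqref{eq:cond}, every $\rho$ of conductor at most $X$ comes from at least two pairs with $D\leq 8\sqrt X$. The number of these $\rho$ is therefore at most
\begin{equation}\label{eq:upper}
\Big(\frac{c_0}4+o(1)\Big)X\log X.
\end{equation}

By the zero density estimate \cite[Theorem 12.2]{M} there are $O(U^{2/3})$ irregular fields with $D\leq U$, so they contribute $O(1)$ to \eqref{eq:ck}. For regular $K$ with $D=X^\alpha$ and $\alpha\leq1/6-\eps$ we have, uniformly,
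\begin{equation}\label{eq:slice}
\mathcal P(K,X)\geq1-(3/2-3\alpha)^{-3}-o(1).
\end{equation}
Indeed, it suffices to check this along sequences on which $\alpha$ tends to a limit $\alpha_0$. Then \eqref{eq:range} holds for every $\theta<1/4-3\alpha_0/2$ by \eqref{eq:hk}, and we apply Lemma \ref{lem:zeta}(iii) and Proposition \ref{main}(i). We have
\[
\int_0^{1/6}\big(1-(3/2-3\alpha)^{-3}\big)\,d\alpha=\frac2{27}.
\]
So by \eqref{eq:count} and \eqref{eq:ck} there are at least $(2c_0/27-o(1))X\log X$ pairs with $D\leq X^{1/6}$ and $L(1/2,\chi)\neq0$.

We discard the pairs for which $Dq(\chi)$ is a square times an integer not exceeding $2X^{1/3}$. There are $O(X^{2/3})$ such values of $Dq(\chi)$, and each comes from $O(X^\eps)$ pairs by the divisor bound and \eqref{eq:hk}. If $\chi$ is Galois invariant, then so is its conductor, and the squarefree part of $Dq(\chi)$ divides $D$. Thus every remaining pair gives a representation with image $D_4$. It also has $D'>X^{1/6}$ by \eqref{eq:cond}, so each representation arises from at most two remaining pairs. We obtain at least $(c_0/27-o(1))X\log X$ representations with nonzero central value. Comparison with \eqref{eq:upper} proves the first assertion.

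By \cite{S}, a positive proportion of quadratic fields have $\zeta_K(1/2)\neq0$. Since $L(1,\chi_K)$ has a limiting distribution on $(0,\infty)$ \cite{GS}, a positive proportion are in addition regular and have $c_K\gg1$. Applying \eqref{eq:count} and \eqref{eq:slice} to those with $D\leq X^{1/12}$, we get $\gg X\log X$ pairs with $\zeta_K(1/2)L(1/2,\chi)\neq0$. After the same discarding, this proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
If the theorem fails for some $n$ and $\eps$, there is a sequence of counterexamples $(K,B)$ with $\log B/\log2D\to\infty$. Put $X=DB$. By Lemma \ref{lem:zeta}(ii) a subsequence has a parameter. This contradicts Proposition \ref{main}(ii), the trivial character being negligible by \eqref{eq:count}.
\end{proof}

\section{Proof of Proposition \ref{main} - preparations}\label{sec:prep}

Let $k\in\{1,2\}$ and $\alpha=(\alpha_1,\dots,\alpha_k)\in\mathbb C^k$. For $J\subseteq\{1,\dots,k\}$ put $\alpha_J=\sum_{i\in J}\alpha_i$, and let $\alpha^J$ be obtained from $\alpha$ by changing the signs of the entries indexed by $J$. With $s_i=1/2+\alpha_i$ we write, at a prime $\fp$,
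\[
x_i=p^{-s_i},\qquad a=x_1+x_2,\qquad b=x_1x_2,
\]
with the convention that $x_2=0$ if $k=1$. Define
\[
r_\fp(e)=\frac{(1-1/p)(1-b)}{1-b/p}\times\begin{cases}a&\text{if $e$ is odd},\\ 1+b&\text{if $e\geq2$ is even},\end{cases}
\]
and $R(\alpha;\fl)=R(\alpha)\prod_{\fp^e\|\fl}r_\fp(e)$, where
\[
R(\alpha_1)=\zeta^S(1+2\alpha_1),\quad R(\alpha_1,\alpha_2)=\frac{\zeta^S(1+2\alpha_1)\zeta^S(1+2\alpha_2)\zeta^S(1+\alpha_1+\alpha_2)}{\zeta^S(2+\alpha_1+\alpha_2)}.
\]
The next result is proved in Section \ref{sec:tw}.

\begin{proposition}\label{twisted}
Let $\xi$ be a nontrivial type, $B\geq1$ and $0<\delta<1/100$. Suppose that $|\alpha_i|\leq\delta$ and that the $2^k$ numbers $\alpha_J$ are distinct. Then, for an absolute constant $C$,
\begin{align*}
&\sum_{d\in\cD_\xi}\chi_d(\fl)W\Big(\frac{|d|}B\Big)\prod_{i\leq k}L(\tfrac12+\alpha_i,d)\\
&\qquad=c_\xi B\sum_J\widetilde W(1-\alpha_J)X^{-\alpha_J}R(\alpha^J;\fl)\prod_{i\in J}\gamma(\tfrac12+\alpha_i)\\
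&\qquad\qquad+O\big(hD^{5/2}(BN\fl)^{1/2}(XN\fl)^{C\delta}\big).
\end{align*}
\end{proposition}

We insert this into the mollified moments
\[
S_k=\sum_{d\in\cD_\xi}\big(L(\tfrac12,d)M(d)\big)^kW\Big(\frac{|d|}B\Big).
\]
As in \cite[Appendix D]{GT}, we stay to the right of the line $\re s=1$ by writing
\begin{equation}\label{eq:P}
P(x)=\int_{\mathbb R}\check P(t)e^{-zx}\,dt,\qquad z=1+it,
\end{equation}
with $\check P$ a Schwartz function. The main terms then have the shape familiar from the ratios conjecture \cite{CS}. With $g=g_\eta$, let $\cK_1(z)$ and $\cK_2(z_1,z_2)$ be the values at $\tau=0$ of
\begin{gather}
\sum_{\tau'=\pm\tau}e^{\tau'/2}\frac{g(2\tau')}{g(z+\tau')},\label{eq:K1}\\
\sum_{\tau_1'=\pm\tau_1}\ \sum_{\tau_2'=\pm\tau_2}e^{(\tau_1'+\tau_2')/2}\,\frac{g(2\tau_1')g(2\tau_2')g(\tau_1'+\tau_2')g(z_1+z_2)}{\prod_{i,j\leq2}g(z_j+\tau_i')}.\label{eq:K2}
\end{gather}
These expressions are holomorphic in $|\tau_i|<1$. Indeed, they have at most simple poles along $\tau_i=0$ and $\tau_1=\pm\tau_2$, and they are invariant under the reflections in these hyperplanes. Put
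\[
I_k=\int_{\mathbb R^k}\cK_k(z_1,\dots,z_k)\prod_{j\leq k}\check P(t_j)\,dt_j,\qquad z_j=1+it_j.
\]

\begin{lemma}\label{lem:mom}
Along a sequence with parameter $\eta$ that satisfies \eqref{eq:range}, we have
\[
S_k=c_\xi B\big(\widetilde W(1)I_k+O(Y^{-1/2})+o(1)\big)
\]
for $k=1,2$, uniformly over the nontrivial types $\xi$.
\end{lemma}

\begin{proof}
Open the mollifiers and apply Proposition \ref{twisted} with $\fl=\fm_1\cdots\fm_k$ and $\alpha_i=\tau_i/\cL$. We recover $S_k$ by averaging over the circles $|\tau_1|=1/4$ and $|\tau_2|=1/2$. The error terms contribute
\[
\ll hD^{5/2}B^{1/2}X^{2\theta+O(\delta)}=\kappa B\cdot h\kappa^{-1}D^3X^{2\theta-1/2+O(\delta)},
\]
which is $o(c_\xi B)$ by \eqref{eq:range} if $\delta$ is small enough.

In the main term with $J=\emptyset$ we use \eqref{eq:P}. Since $\re(z_j\pm\tau_i)\geq1/2$, the sums over the $\fm_j$ converge absolutely. With $m_j=p^{-1/2-z_j/\cL}$, and $m_2=0$ if $k=1$, they give an Euler product with factors
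\[
1-(m_1+m_2)r_\fp(1)+m_1m_2r_\fp(2)=\frac{\prod_{i,j}(1-x_im_j)}{1-m_1m_2}\big(1+O(p^{-3/2})\big).
\]
Multiplying by $R(\alpha)$ we obtain
\[
\big(1+O(Y^{-1/2})\big)\frac{\prod_{i\leq j}\zeta^S(1+(\tau_i+\tau_j)/\cL)\prod_{i<j}\zeta^S(1+(z_i+z_j)/\cL)}{\prod_{i,j}\zeta^S(1+(z_j+\tau_i)/\cL)}.
\]
The other $J$ give the same expression with the signs of some $\tau_i$ changed.

There are $k^2$ zeta functions in both the numerator and the denominator. By \eqref{eq:param} the quotient therefore tends to the corresponding quotient of values of $g$, and by Lemma \ref{lem:zeta}(i) it is bounded by a fixed polynomial in the $|z_j|$. Also $\widetilde W(1-\alpha_J)\to\widetilde W(1)$, $\gamma(1/2+\alpha_i)\to1$ and $X^{-\alpha_J}=e^{-\tau_J}$. The limit of the sum over $J$ is thus $\widetilde W(1)e^{-\sum_i\tau_i/2}$ times \eqref{eq:K1} or \eqref{eq:K2}, and its mean over the circles is $\widetilde W(1)\cK_k$. The lemma follows by dominated convergence.
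\end{proof}

\section{The mollification}

We now evaluate $I_1$ and $I_2$ and choose $P$. If $A(\tau)=\sum_jA_j\tau^j$, then expansion in power series shows that at $\tau=0$
\begin{equation}\label{eq:A}
\sum_{\tau_i'=\pm\tau_i}\frac{A(\tau_1')A(\tau_2')}{4\tau_1'\tau_2'}=A_1^2,\qquad \sum_{\tau_i'=\pm\tau_i}\frac{A(\tau_1')A(\tau_2')}{4\tau_1'\tau_2'(\tau_1'+\tau_2')}=A_1A_2-A_0A_3.
\end{equation}
In \eqref{eq:P}, multiplication by $z$ corresponds to $-d/dx$. Multiplication by $1/(z+\eta)$, for $\eta\geq0$, corresponds to $P\mapsto\int_x^\infty e^{\eta(x-y)}P(y)\,dy$. We also use $1/(z_1+z_2)=\int_0^\infty e^{-(z_1+z_2)x}\,dx$.

\subsection{The case $\eta=\infty$}\label{sec:inf}

Here $\cK_1(z)=1+z/2$. The second formula in \eqref{eq:A}, with $A(\tau)=e^{\tau/2}(z_1+\tau)(z_2+\tau)$, gives
\[
\cK_2(z_1,z_2)=\cK_1(z_1)\cK_1(z_2)+\frac{z_1^2z_2^2}{24(z_1+z_2)}.
\]
Consequently
\[
I_1=P(0)-\tfrac12P'(0)=\int_0^\theta(x+\tfrac12)P''(x)\,dx,\qquad I_2=I_1^2+\frac1{24}\int_0^\theta P''(x)^2\,dx.
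\]
Let $P''$ approach $x+1/2$ in $L^2[0,\theta]$. Both integrals then tend to $((1+2\theta)^3-1)/24$, and so
\begin{equation}\label{eq:ratio1}
I_1^2/I_2\longrightarrow1-(1+2\theta)^{-3}.
\end{equation}
This agrees with Soundararajan's formula \cite{S} over $\mathbb Q$. At $\theta=1/4$ it equals $19/27$.

\subsection{The case $\eta<\infty$}

Put $u(z)=z/(z+\eta)$ and $u_j=u(z_j)$.

\begin{lemma}\label{lem:ker}
We have $\cK_1=1+\frac\eta2u+u^2$ and, with $\lambda=\eta^3/24+\eta^2/4-4$,
\[
\cK_2=\cK_1(z_1)\cK_1(z_2)+u_1^2u_2^2\bigg(\lambda\Big(1+\frac\eta{z_1+z_2}\Big)+\cK_1(z_1)\cK_1(z_2)\Big(1+\frac{2\eta}{z_1+z_2}\Big)\bigg).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:K1}, $\cK_1$ is the derivative at $\tau=0$ of $(2\tau+\eta)e^{\tau/2}u(z+\tau)$. Since $\eta u'=(1-u)^2$, the first formula follows.

Let $E(\tau)=e^{\tau/2}u(z_1+\tau)u(z_2+\tau)=\sum_jE_j\tau^j$, and apply \eqref{eq:A} with $A=(2\tau+\eta)E$. This gives
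\begin{align*}
\frac{\cK_2}{g(z_1+z_2)}&=A_1^2+\eta(A_1A_2-A_0A_3)\\
&=4E_0^2+8\eta E_0E_1+3\eta^2E_1^2+\eta^3(E_1E_2-E_0E_3).
\end{align*}
If $\log E=\sum_jl_j\tau^j$, then $E_1=E_0l_1$ and $E_1E_2-E_0E_3=E_0^2(l_1^3/3-l_3)$. Put
\[
v_j=\frac\eta{z_j}-\frac\eta{z_j+\eta}=\frac\eta{z_j}\cdot\frac\eta{z_j+\eta}=u_j+u_j^{-1}-2.
\]
Then $m:=\eta l_1=\eta/2+v_1+v_2$ and $\eta^3l_3=\sum_j(v_j^3/3+v_j^2)$. Hence
\begin{align*}
\frac{\cK_2}{g(z_1+z_2)u_1^2u_2^2}&=4+8m+3m^2+\frac{m^3}3-\sum_{j\leq2}\Big(\frac{v_j^3}3+v_j^2\Big)\\
&=\Big(2+\frac\eta2+v_1\Big)\Big(2+\frac\eta2+v_2\Big)(2+v_1+v_2)+\lambda.
\end{align*}
Now $u_j(2+\eta/2+v_j)=\cK_1(z_j)$. From $g(z_1+z_2)=(1-u_1u_2)/(u_1+u_2-2u_1u_2)$ we also get
\[
g(z_1+z_2)u_1u_2(2+v_1+v_2)=1+u_1^2u_2^2\Big(1+\frac{2\eta}{z_1+z_2}\Big),
\]
and the second formula follows.
\end{proof}

\begin{lemma}\label{lem:exc}
For each $0\leq\eta<\infty$ there are $\theta<1/4$ and $P$ such that $I_1>0$ and $I_2<\frac{27}{19}I_1^2$.
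\end{lemma}

\begin{proof}
If $\eta=0$ then $I_1=2P(0)$ and $I_2=I_1^2$, and there is nothing to prove. Let $\eta>0$ and put $\ell=\eta/4$, so that $\lambda=8\ell^3/3+4\ell^2-4$. Define $\phi$ on $[0,\infty)$ by
\[
\phi(\eta x)=\int_{\mathbb R}u(z)^2\check P(t)e^{-zx}\,dt.
\]
In the rescaled variable, multiplication by $u$ and by $u^{-1}$ correspond to the operators
\[
U\phi(x)=\phi(x)-\int_x^\infty e^{x-y}\phi(y)\,dy,\qquad U^{-1}\phi(x)=\phi(x)+\int_x^\infty\phi(y)\,dy.
\]
It follows that $\phi$ can be any smooth function on $[0,\infty)$ that vanishes beyond $\eta\theta$. With $\Psi=(1+2\ell U+U^2)\phi$, Lemma \ref{lem:ker} gives
\begin{align*}
I_1&=(2+2\ell)\phi(0)+\int_0^\infty(2+2\ell+x)\phi(x)\,dx,\\
I_2-I_1^2&=\lambda\Big(\phi(0)^2+\int_0^\infty\phi^2\Big)+\|\Psi\|^2,\qquad \|\Psi\|^2:=\Psi(0)^2+2\int_0^\ell\Psi^2.
\end{align*}
These quantities depend continuously on $\phi(0)$ and on $\phi\in L^2[0,\ell]$. We seek a strict inequality, and $\eta\theta\to\ell$ as $\theta\to1/4$. We may therefore test them on the function equal to $2+2\ell+x$ on $[0,\ell]$ and to zero beyond. For this choice
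\[
I_1=\phi(0)^2+\int_0^\ell\phi^2=4+12\ell+14\ell^2+\tfrac{19}3\ell^3.
\]
So we must show that $\|\Psi\|^2$ is smaller than
\begin{equation}\label{eq:target}
I_1\Big(\frac8{19}I_1-\lambda\Big)=I_1\,\frac{108+96\ell+36\ell^2}{19}\geq22+88\ell+147\ell^2+129\ell^3+58\ell^4.
\end{equation}

Write $r=\ell-x\in[0,\ell]$. Then $\phi=2+3\ell-r$, and
\[
U\phi=(3+3\ell)e^{-r}-1,\qquad U^2\phi=\big(2+3\ell-(3+3\ell)r\big)e^{-r}.
\]
Thus $\Psi=2+\ell-r+(2+9\ell+6\ell^2-(3+3\ell)r)e^{-r}$. Since $2-r\leq(2+r)e^{-r}$ for $r\geq0$, we obtain
\[
0\leq\Psi\leq(4+10\ell+6\ell^2)\Psi_1+\ell\Psi_2,\qquad \Psi_1=e^{-r},\quad\Psi_2=1-(1+3r)e^{-r}.
\]
We have $\|\Psi_1\|=1$. Since $|\Psi_2|\leq1$, we have $\|\Psi_2\|^2\leq1+2\ell$. The inner product of $\Psi_1$ and $\Psi_2$ is $1-e^{-\ell}-\frac32(1-e^{-2\ell})\leq0$. Therefore
\[
\|\Psi\|^2\leq(4+10\ell+6\ell^2)^2+\ell^2(1+2\ell)=16+80\ell+149\ell^2+122\ell^3+36\ell^4.
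\]
This is smaller than the right side of \eqref{eq:target}, because $2\ell^2\leq\ell+\ell^3$.
\end{proof}

\subsection{Wrapping up}

Suppose that \eqref{eq:range} holds and that $I_1>0$. Take $0\leq W\leq\mathbf 1_{[0,1]}$ with $\widetilde W(1)$ close to $1$. The numbers $L(1/2,d)M(d)$ are real, so the Cauchy--Schwarz inequality gives
\[
S_1^2\leq S_2\sum_{\substack{d\in\cD_\xi\\ L(1/2,d)\neq0}}W\Big(\frac{|d|}B\Big).
\]
In particular $I_2>0$. By \eqref{eq:o2} and \eqref{eq:o3}, the terms with $\fj\neq1$ contribute $c_\xi B(O(1/Y)+o(1))$ to the last sum. By Lemma \ref{lem:mom}, each nontrivial type therefore contains at least
\[
c_\xi B\big(\widetilde W(1)I_1^2/I_2+O(Y^{-1/2})+o(1)\big)
\]
characters with $q(\chi)\leq B$ and $L(1/2,\chi)\neq0$.

The trivial type accounts for a fraction at most $2^{-\pi(Y)}$ of $\sum_\xi c_\xi$. So the sum of $c_\xi$ over the other types is $c_K(1+O(Y^{-1/2}))$. We divide by the count \eqref{eq:count}, let $X\to\infty$, then $Y\to\infty$, and finally $\widetilde W(1)\to1$. This yields
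\[
\liminf\mathcal P(K,X)\geq I_1^2/I_2.
\]
Part (i) of Proposition \ref{main} now follows from \eqref{eq:ratio1}. In part (ii) the condition \eqref{eq:range} holds for every $\theta<1/4$, by \eqref{eq:hk}. We use \eqref{eq:ratio1} if $\eta=\infty$, and Lemma \ref{lem:exc} otherwise.

\section{The twisted moments}\label{sec:tw}

It remains to prove Proposition \ref{twisted}. For $s=(s_1,\dots,s_k)$ put
\[
Z(s,w)=\sum_{d\in\cD_\xi}\frac{\chi_d(\fl)}{|d|^w}\prod_{i\leq k}L(s_i,d),\qquad\sigma_i=\re s_i,\quad\omega=\re w.
\]
We continue $Z$ by the method of Diaconu, Goldfeld and Hoffstein \cite{DGH}. We use Theorem \ref{thm:poisson} in place of residue symbols, so that $S$ need not contain the ramified primes or generate the class group. This keeps the dependence on $K$ explicit.

\subsection{Local computations}

Put $y=p^{-w}$. For $k=2$ let $\mathcal E(s,w)=\zeta^T(s_1+s_2+2w-1)$, whose Euler factors are $(1-pby^2)^{-1}$. For $k=1$ let $\mathcal E=1$. When $\sigma_i>1$ and $\omega>1$ we have
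\begin{equation}\label{eq:Zloc}
\mathcal E(s,w)Z(s,w)=\sum_{\chi\in\cX}\prod_vf_v(\chi_v),
\end{equation}
with the following local functions. For $v\in S$, $f_v$ is $q(\xi_v)^{-w}$ times the indicator of $\xi_v$. For $\fp^e\|\fl$ with $e\geq1$,
\[
f_\fp(\nu)=\frac{\nu^e}{(1-\nu x_1)(1-\nu x_2)}.
\]
For $\fp\notin T$,
\[
f_\fp(\nu)=\frac{y^{1-\nu^2}}{(1-pby^2)(1-\nu x_1)(1-\nu x_2)}\sum_{j\geq0}y^{2j}\prod_{i\leq k}C_{\fp^j}(s_i,\chi),\qquad\nu=\chi(\fp).
\]
For $\fp\notin T$ we also put $G_\fp(\nu;s,w)=(1-\nu y)\widehat{f_\fp}(\nu)$, and we write
\[
s_i'=s_i+w-\tfrac12,\qquad w'=1-w.
\]
The next lemma is a form of the local functional equation of the quadratic $A_3$ series \cite{CG}.

\begin{lemma}\label{lem:loc}
Let $\Delta=(1-p^2b^2y^2)\prod_{i\leq2}(1-x_i^2)(1-px_i^2y^2)$. Then
\begin{align*}
G_\fp(0;s,w)&=a(1-pb^2y^2)/\Delta,\\
G_\fp(\nu;s,w)&=\big((1+b)(1+pby^2)(1+\nu by)-\nu a^2y(1+\nu pby)\big)/\Delta\qquad(\nu=\pm1).
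\end{align*}
Consequently $G_\fp(\pm1;s',w')=G_\fp(\pm1;s,w)$ and $G_\fp(0;s',w')=p^{1/2-w}G_\fp(0;s,w)$.
\end{lemma}

\begin{proof}
Let $t=y^2$, $A_i=px_i^2$ and $[j]_i=1+A_i+\dots+A_i^j$, with $[-1]_i=0$. By \eqref{eq:C} we have $C_{\fp^j}(s_i,\chi)=[j]_i-\nu x_i[j-1]_i$. Put $\Delta_0=(1-t)(1-A_1t)(1-A_2t)(1-A_1A_2t)$. Summing geometric series, we find
\[
\sum_{j\geq0}[j]_1[j]_2t^j=\frac{1-A_1A_2t^2}{\Delta_0},\quad\sum_{j\geq0}[j-1]_1[j]_2t^j=\frac{t(1+A_2-A_2(1+A_1)t)}{\Delta_0}.
\]
We have $A_1A_2=p^2b^2$ and $x_1A_2+x_2A_1=pab$. The factor $1-pbt$ then cancels, and we obtain
\begin{align*}
(1-t)\Delta f_\fp(\nu)&=\big((1+pbt)(1+bt)-\nu at(1+pb)\big)(1+b+\nu a)\qquad(\nu=\pm1),\\
(1-t)\Delta f_\fp(0)&=y(1+pbt)\big((1+b)^2-a^2\big).
\end{align*}
Hence $(1-t)\Delta f_\fp^-=a(1-t)(1-pb^2t)$ and, for $\nu=\pm1$,
\[
(1-t)\Delta\big(f_\fp^++\nu f_\fp(0)\big)=(1+\nu y)\big((1+b)(1+pbt)(1+\nu by)-\nu a^2y(1+\nu pby)\big).
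\]
By \eqref{eq:hat} these are the stated formulas.

The substitution $(s,w)\mapsto(s',w')$ sends $x_i$ to $\sqrt p\,x_iy$ and $y$ to $1/(py)$. It fixes $\Delta$, $by$ and $a^2y$, interchanges $b$ and $pby^2$, and multiplies $a$ by $p^{1/2-w}$. This gives the last assertion.
\end{proof}

\subsection{Three regions}

Let
\[
Q(s,w)=\prod_{J\subseteq\{1,\dots,k\}}\Big(w-1+\sum_{i\in J}(s_i-\tfrac12)\Big),\qquad\Phi=QZ.
\]
We show that $\Phi$ is holomorphic in each of the convex tubes
\begin{gather*}
\Omega_1=\Big\{\omega>1+\sum_i\max(0,\tfrac12-\sigma_i)\Big\},\\
\Omega_2=\{\sigma_i>2,\ \sigma_i+\omega>2\},\qquad\Omega_3=\{\omega<0,\ \sigma_i+\omega>1\},
\end{gather*}
where the conditions are imposed for all $i\leq k$. In each case our estimates also show that $\Phi$ has polynomial growth when the real parts stay in a compact subset of the base.

Since $\xi$ is nontrivial, every $L(s,d)$ is entire. By Lemma \ref{lem:ms}, \eqref{eq:fe} and the Cauchy--Schwarz inequality, the series $Z$ converges absolutely and locally uniformly in $\Omega_1$.

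Next, applying Theorem \ref{thm:poisson} to \eqref{eq:Zloc} gives
\begin{equation}\label{eq:dual1}
\mathcal E(s,w)Z(s,w)=\sum_{\psi\in\cX}L^T(w,\psi)\prod_{v\in T}\widehat{f_v}(\psi_v)\prod_{\fp\notin T}G_\fp(\psi(\fp);s,w).
\end{equation}
In $\Omega_2$ we have $G_\fp(\pm1;s,w)=1+O(p^{-3})$ and $G_\fp(0;s,w)\ll p^{-\min\sigma_i}$. In the conductor aspect we also have $(w-1)L(w,\psi)\ll q(\psi)^{\max(1/2,1/2-\omega)+\eps}$. After multiplication by $w-1$ the terms of \eqref{eq:dual1} therefore decay like $q(\psi)^{-3/2+\eps}$, and $(w-1)Z$ is holomorphic in $\Omega_2$.

The pole at $w=1$ comes from $\psi=1$. At $y=1/p$, Lemma \ref{lem:loc} gives
\[
G_\fp(1;s,1)=\frac1{(1-x_1^2)(1-x_2^2)(1-b)}.
\]
For $\fp^e\|\fl$, the number $(1-x_1^2)(1-x_2^2)\widehat{f_\fp}(1)$ is $a$ or $1+b$ according as $e$ is odd or even. Collecting the factors, we obtain
\begin{equation}\label{eq:res}
\operatorname*{Res}_{w=1}Z(s,w)=c_\xi R(\alpha;\fl),\qquad s_i=\tfrac12+\alpha_i.
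\end{equation}

The third region supplies the dependence on $K$ and $\fl$.

\begin{lemma}\label{lem:O3}
The function $\Phi$ continues from $\Omega_2\cap\Omega_3$ to $\Omega_3$. If
\begin{equation}\label{eq:O3}
-5\delta\leq\omega\leq-\delta\qquad\text{and}\qquad\sigma_i+\omega\geq1+\delta\quad(i\leq k),
\end{equation}
then
\[
\Phi(s,w)\ll hD^2N\fl^{1/2}(DN\fl)^{12\delta}(2+|s|+|w|)^{O(n)}.
\]
\end{lemma}

\begin{proof}
In $\Omega_2\cap\Omega_3$ we apply the functional equation of $L(w,\psi)$ in \eqref{eq:dual1}. By Lemma \ref{lem:loc}, the part of $q(\psi)^{1/2-w}$ outside $T$ turns $G_\fp(\,\cdot\,;s,w)$ into $G_\fp(\,\cdot\,;s',w')$. The right side of \eqref{eq:dual1} becomes
\[
D^{1/2-w}\sum_{\psi\in\cX}\prod_{v\in T}H_v(\psi_v)\prod_{\fp\notin T}\widehat{f_\fp}(\psi(\fp);s',w'),
\]
where
\[
H_v(\psi_v)=\widehat{f_v}(\psi_v)\,q(\psi_v)^{1/2-w}\frac{L_v(1-w,\psi_v)}{L_v(w,\psi_v)}.
\]
Here $\re s_i'>1$ and $\re w'>1$, so we may use Theorem \ref{thm:poisson} a second time. Writing $q^T(\chi)$ for the part of $q(\chi)$ outside $T$, we get
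\begin{equation}\label{eq:dual2}
Z(s,w)=D^{1/2-w}\frac{\mathcal E(s',w')}{\mathcal E(s,w)}\sum_{\chi\in\cX}\prod_{v\in T}\widehat{H_v}(\chi_v)\sum_{(\fj,\fl)=1}\frac{\prod_{i\leq k}L^T(s_i',\chi)C_\fj(s_i',\chi)}{(q^T(\chi)N\fj^2)^{1-w}}.
\end{equation}

Throughout $\Omega_3$ we have $\sigma_i>1$ and $\re s_i'>1/2$. The functions $H_v$ are holomorphic there, and both factors $\mathcal E$ are absolutely convergent Euler products. By Lemma \ref{lem:ms} the series \eqref{eq:dual2} converges in $\Omega_3$. Its only poles are at $s_i'=1$, from $\chi=1$, and they are cancelled by $Q$.

Now assume \eqref{eq:O3}. The factors $\mathcal E^{\pm1}$ are $O(1)$, and the places of $S$ contribute $\ll(2+|w|)^{O(n)}$. Let $\fp^e\|\fl$. Then $f_\fp^\pm\ll1$, and $f_\fp^+\ll1/p$ if $e$ is odd. Thus $H_\fp(0)\ll p^{1/2-\omega}$ and $H_\fp(\pm1)\ll|f_\fp^+|p^{-\omega}$. By \eqref{eq:hat},
\[
\widehat{H_\fp}(\pm1)\ll p^{1/2-\omega},\qquad\widehat{H_\fp}(0)\ll|f_\fp^+|p^{-\omega}\ll p^{e/2-1-\omega}.
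\]
In all cases $\widehat{H_\fp}(\chi_\fp)\ll p^{e/2-2\omega}q(\chi_\fp)^{\omega-1}$. The sum over $\fj$ converges, and the omitted Euler factors cost $O(N\fl^\eps)$. The double sum in \eqref{eq:dual2} is therefore
\[
\ll N\fl^{1/2+12\delta}(2+|w|)^{O(n)}\sum_{\chi\in\cX}q(\chi)^{-1-\delta}\prod_{i\leq k}|L(s_i',\chi)|.
\]
We apply the Cauchy--Schwarz inequality and Lemma \ref{lem:ms} to the terms $\chi\neq1$, and the convexity bound to $(s_i'-1)\zeta_K(s_i')$. Since $|D^{1/2-w}|\leq D^{1/2+5\delta}$, the lemma follows.
\end{proof}

\subsection{Assembling the regions}

Let
\[
\iota(s,w)=\Big(1-s_1,\dots,1-s_k,\ w+\sum_i(s_i-\tfrac12)\Big).
\]
This involution preserves $\Omega_1$ and $Q$. By \eqref{eq:fe},
\begin{equation}\label{eq:iota}
\Phi(s,w)=\Phi(\iota(s,w))\prod_{i\leq k}D^{1/2-s_i}\gamma(s_i).
\end{equation}
This continues $\Phi$ to $\iota\Omega_2\cup\iota\Omega_3$, where all $\sigma_i<0$. The tubes $\Omega_3,\Omega_2,\Omega_1,\iota\Omega_2,\iota\Omega_3$ form a chain in which only neighbours meet, so $\Phi$ is single-valued on their union. By Bochner's theorem \cite{B}, a holomorphic function on a connected tube extends to its convex hull. Hence $\Phi$ extends to the convex hull of the five tubes.

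Such an extension takes no new values, as one sees by applying the theorem to the reciprocal of the function minus a constant. We use this for $\Phi(s,w)\exp(w^2+\sum_is_i^2)$ on tubes over relatively compact connected parts of the base. It shows that this function is bounded over every compact part of the base of the hull.

Now let $|s_i-1/2|\leq\delta$ and $k/4+2\delta\leq\omega\leq2$. Put $c=2(\omega+3\delta)/k$, so that $c\geq1/2+5\delta$, and consider the points
\[
\mathbf x(z)=(s_1+z,\dots,s_k+z,\ w-kz/2),\qquad|\re z|\leq c.
\]
If $\re z=c$, then the last coordinate of $\mathbf x(z)$ has real part $-3\delta$, and $\mathbf x(z)$ satisfies \eqref{eq:O3}. If $\re z=-c$, then the coordinates of $\iota\mathbf x(z)$ have real parts $1-\sigma_i+c$ and $-3\delta+\sum_j(\sigma_j-1/2)$, and again \eqref{eq:O3} holds. So $\mathbf x(z)$ lies in the convex hull throughout the strip, and $e^{4z^2}\Phi(\mathbf x(z))$ is bounded there.

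We apply the three lines theorem. On the right edge we use Lemma \ref{lem:O3}. On the left edge we use the same lemma together with \eqref{eq:iota}, which costs a factor $D^{k(c+\delta)}$. At $z=0$ we obtain
\[
\Phi(s,w)\ll hD^{2+k(c+\delta)/2}N\fl^{1/2}(DN\fl)^{12\delta}(2+|w|)^{O(n)}.
\]
On the line $\omega=k/4+2\delta$ we have $kc/2\leq1/2+5\delta$ and $|Q|\gg1$. Hence on this line
\begin{equation}\label{eq:Zbound}
Z(s,w)\ll hD^{5/2}N\fl^{1/2}(DN\fl)^{18\delta}(2+|w|)^{O(n)}.
\end{equation}

With $s_i=1/2+\alpha_i$, the sum in Proposition \ref{twisted} equals
\[
\frac1{2\pi i}\int_{(2)}\widetilde W(w)B^wZ(s,w)\,dw.
\]
We move the contour to $\re w=k/4+2\delta$. By \eqref{eq:Zbound} the new integral is within the stated error. We cross at most simple poles at the distinct points $w=1-\alpha_J$. The formula \eqref{eq:res} remains valid by analytic continuation in $s$, since the section $w=1$ of the hull is convex. Finally, \eqref{eq:fe} gives
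\[
Z(\tfrac12+\alpha,w)=Z(\tfrac12+\alpha^J,w+\alpha_J)\prod_{i\in J}D^{-\alpha_i}\gamma(\tfrac12+\alpha_i).
\]
The residue of $Z$ at $w=1-\alpha_J$ is therefore $c_\xi D^{-\alpha_J}R(\alpha^J;\fl)\prod_{i\in J}\gamma(1/2+\alpha_i)$. Since $X=DB$, this proves Proposition \ref{twisted}, and with it Proposition \ref{main}.

\appendix
\section{Poisson summation formula}

The use of Poisson summation to count abelian extensions goes back to Wright \cite{W}, and was developed by Frei, Loughran and Newton \cite{FLN}. We record the quadratic case in the form used above. Let $\mathbf 1_\fp$ be the indicator of the unramified characters in $\cX_\fp$.

\begin{theorem}\label{thm:poisson}
For each place $v$ let $f_v:\cX_v\to\mathbb C$, and suppose that $\sum_\fp\max|f_\fp-\mathbf 1_\fp|<\infty$. Then
\[
\sum_{\chi\in\cX}\prod_vf_v(\chi_v)=\sum_{\psi\in\cX}\prod_v\widehat{f_v}(\psi_v),
\]
and both sides converge absolutely.
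\end{theorem}

\begin{proof}
Let $\mathcal G$ be the restricted product of the $\cX_v$ with respect to the unramified subgroups. It is self-dual under the product of the pairings $\langle\,,\rangle$. By class field theory and Kummer theory, the image of $\cX$ in $\mathcal G$ corresponds to the diagonal image of $K^\times/K^{\times2}$. So $(\chi_v)\in\mathcal G$ annihilates $\cX$ exactly when $\prod_v\chi_v$ is trivial on $K^\times$, that is, when it lies in $\cX$. Only finitely many elements of $\cX$ are unramified at all odd primes, so $\cX$ is discrete. Being its own annihilator, it is cocompact and has covolume $1$ for the self-dual measure.

Since $|\cX_v|=4/|2|_v$, the self-dual measure on $\cX_v$ gives each point the mass $|2|_v^{1/2}/2$. By the product formula we may use the mass $1/2$ at every place instead. If $f_\fp=\mathbf 1_\fp$ for almost all $\fp$, the theorem is now the Poisson summation formula for $\cX\subset\mathcal G$.

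In general, we replace $f_\fp$ by $\mathbf 1_\fp$ for $N\fp>U$ and let $U\to\infty$. At odd primes $\widehat{\mathbf 1_\fp}=\mathbf 1_\fp$, so the functions $\widehat{f_v}$ satisfy the same hypothesis as the $f_v$. The number of $\chi\in\cX$ ramified at exactly a given set of odd primes is bounded independently of that set. The sum of the absolute values on each side is therefore dominated by a convergent Euler product, and we may pass to the limit.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A1} V. Ahlquist, \emph{Non-vanishing of Artin $L$-functions associated with $D_4$-quartic function fields ordered by conductor}, arXiv:2511.14576.

\bibitem{A2} V. Ahlquist, \emph{Averages of Artin characters and their relation to the Davenport--Heilbronn theorem}, arXiv:2610.01837.

\bibitem{ASVW} S. A. Altu\u g, A. Shankar, I. Varma, K. H. Wilson, \emph{The number of $D_4$-fields ordered by conductor}, J. Eur. Math. Soc. \textbf{23} (2021), 2733--2785; theorem numbers refer to arXiv:1704.01729.

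\bibitem{B} S. Bochner, \emph{A theorem on analytic continuation of functions in several variables}, Ann. of Math. \textbf{39} (1938), 14--19.

\bibitem{BPZ} H. M. Bui, K. Pratt, A. Zaharescu, \emph{Exceptional characters and nonvanishing of Dirichlet $L$-functions}, Math. Ann. \textbf{380} (2021), 593--642.

\bibitem{CM} M. \v Cech, K. Matom\"aki, \emph{A note on exceptional characters and non-vanishing of Dirichlet $L$-functions}, arXiv:2303.05277.

\bibitem{CG} G. Chinta, P. E. Gunnells, \emph{Weyl group multiple Dirichlet series constructed from quadratic characters}, Invent. Math. \textbf{167} (2007), 327--353.

\bibitem{CDO} H. Cohen, F. Diaz y Diaz, M. Olivier, \emph{Enumerating quartic dihedral extensions of $\mathbb Q$}, Compositio Math. \textbf{133} (2002), 65--93.

\bibitem{CI} J. B. Conrey, H. Iwaniec, \emph{Critical zeros of lacunary $L$-functions}, Acta Arith. \textbf{195} (2020), 217--268.

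\bibitem{CS} J. B. Conrey, N. C. Snaith, \emph{Applications of the $L$-functions ratios conjectures}, Proc. London Math. Soc. \textbf{94} (2007), 594--646.

\bibitem{DGH} A. Diaconu, D. Goldfeld, J. Hoffstein, \emph{Multiple Dirichlet series and moments of zeta and $L$-functions}, Compositio Math. \textbf{139} (2003), 297--360.

\bibitem{DIPP} A. Diaconu, B. Ion, V. Pa\c sol, A. A. Popa, \emph{On the second moment and non-vanishing of central values of Hecke $L$-functions of $r$-th order characters}, arXiv:2607.27131.

\bibitem{Du} M. E. Durlanik, \emph{Non-vanishing and $1$-level density for Artin $L$-functions of $D_4$ fields}, Ph.D. thesis, University of Toronto.

\bibitem{FLN} C. Frei, D. Loughran, R. Newton, \emph{The Hasse norm principle for abelian extensions}, Amer. J. Math. \textbf{140} (2018), 1639--1685.

\bibitem{G} P. Gao, \emph{Moments and non-vanishing of central values of quadratic Hecke $L$-functions in the Gaussian field}, arXiv:2002.11899.

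\bibitem{GS} A. Granville, K. Soundararajan, \emph{The distribution of values of $L(1,\chi_d)$}, Geom. Funct. Anal. \textbf{13} (2003), 992--1028.

\bibitem{GT} B. Green, T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ., vol. 53, Providence, RI (2004).

\bibitem{M} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math., vol. 227, Springer, Berlin (1971).

\bibitem{O} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\re s>7/8$}, preprint (2026), github.com/openai/math.

\bibitem{Se} J.-P. Serre, \emph{Une ``formule de masse'' pour les extensions totalement ramifi\'ees de degr\'e donn\'e d'un corps local}, C. R. Acad. Sci. Paris \textbf{286} (1978), A1031--A1036.

\bibitem{SST} A. Shankar, A. S\"odergren, N. Templier, \emph{Central values of zeta functions of non-Galois cubic fields}, arXiv:2107.10900.

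\bibitem{S} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$}, Ann. of Math. \textbf{152} (2000), 447--488.

\bibitem{St} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. \textbf{23} (1974), 135--152.

\bibitem{W} D. J. Wright, \emph{Distribution of discriminants of abelian extensions}, Proc. London Math. Soc. \textbf{58} (1989), 17--50.

\bibitem{Z} D. Zagier, \emph{Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields}, Modular functions of one variable VI, Lecture Notes in Math., vol. 627, Springer, Berlin (1977), 105--169.

\end{thebibliography}
\end{document}
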